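# Convergence of Dziuk's piecewise linear method for mean curvature flow of closed surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dziuk's method (1990) moves a triangulated surface by its discrete mean curvature. For general closed surfaces, its convergence has been known only when the flat triangles are replaced by curved elements of degree at least three. We prove convergence of the original piecewise linear method, with $L^2$ error $O(\tau+h^2)$, on arbitrary quasi-uniform meshes. If $\tau\ge K_*h^2$, the result holds on any compact interval of smooth existence. With no relation between $\tau$ and $h$, it holds up to a time independent of both, and afterwards for as long as the computed mesh stays regular.

## 1. Introduction

Let $\Gamma(0)\subset\mathbb R^3$ be a smooth closed connected surface. Let $X:\Gamma(0)\times[0,T]\to\mathbb R^3$ be a smooth family of embeddings with
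$$\partial_tX=\Delta_XX,\qquad X(0)=\mathrm{id},$$
where $\Delta_X$ is the Laplacian of the induced metric. Write $\Gamma(t)$ for the image of $X(t)$.

Call a triangulated surface *$\Lambda$-regular* if each triangle is the image of an equilateral triangle of side $h$ under an affine map with singular values in $[\Lambda^{-1},\Lambda]$. Let $\Gamma_h^0$ be $\Lambda_0$-regular with vertices on $\Gamma(0)$, and assume that the nearest-point projection $\Gamma_h^0\to\Gamma(0)$ is a homeomorphism. Let $S_h$ be the space of continuous piecewise affine functions on $\Gamma_h^0$, and $I_h$ the nodal interpolation operator.

Put $t_m=m\tau$, $x^0=\mathrm{id}$ and $\Gamma_h^m=x^m(\Gamma_h^0)$. Dziuk's method [1] determines $x^{m+1}\in S_h^3$ by
$$\int_{\Gamma_h^m}\frac{x^{m+1}-x^m}{\tau}\cdot\psi+\int_{\Gamma_h^m}\nabla x^{m+1}:\nabla\psi=0\qquad\text{for all }\psi\in S_h^3.\tag{1}$$
This system is uniquely solvable if no triangle of $\Gamma_h^m$ is degenerate.

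### Previous results

- **Curves.** Convergence with linear elements goes back to Dziuk [2]. Bai [3] recently proved the optimal $L^2$ rate for a stabilized variant with $\tau\simeq h^2$.
- **Dziuk's method for closed surfaces.** B. Li [4] treated the semidiscrete method with elements of degree $k\ge6$. Bai and Li [5] treated the fully discrete method with $k\ge3$, under an upper bound on $\tau$ in terms of $h$.
- **Other methods.** Kovács, Li and Lubich [6] discretize additional evolution equations for the normal and the curvature. Li and Tang [7] extended the analysis of that formulation to linear elements. A method with minimal deformation rate converges for $k\ge3$ [8]. The Barrett–Garcke–Nürnberg method converges for curves [9, 10], and for surfaces when $k\ge6$ and $\tau\simeq h^2$ [11].

Convergence of Dziuk's method with linear elements on closed surfaces is recorded as open in [4, §6] and [12, §4.7.1]. I know of no earlier proof, even for a short time.

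### New results

We say that *the error estimates hold at step $m$* if there is a homeomorphism $\Phi:\Gamma(t_m)\to\Gamma_h^m$, bi-Lipschitz with constant $C$, such that
$$\begin{gathered}\|\Phi-\mathrm{id}\|_{L^2}\le C(\tau+h^2),\\ \|\Phi-\mathrm{id}\|_{H^1}+\|\Phi-\mathrm{id}\|_{L^\infty}+\|x^m-I_hX(t_m)\|_{L^2(\Gamma_h^0)}\le C(\tau+h).\end{gathered}\tag{2}$$
In particular, $\Gamma_h^m$ is embedded, and both the Hausdorff distance and the $L^2$ error of the normal are $O(\tau+h)$. The spatial orders for $\Phi$ in $L^2$ and $H^1$ are those of interpolation.

**Theorem 1.** There are positive constants $K_*,T_0,h_0,\tau_0,C$, depending only on the flow and on $\Lambda_0$, with the following property. For $h\le h_0$ and $\tau\le\tau_0$, the scheme (1) is well defined, $\Gamma_h^m$ is $C$-regular, and (2) holds

- (a) for all $t_m\le T$, if $\tau\ge K_*h^2$;
- (b) for all $t_m\le T_0$, with no relation between $\tau$ and $h$.

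**Theorem 2.** For every $\Lambda'$ there are $h_0,\tau_0,C>0$ with the following property. Let $h\le h_0$, $\tau\le\tau_0$ and $t_n\le T$. If $\Gamma_h^m$ is $\Lambda'$-regular for all $m<n$, then (2) holds at step $n$.

**Corollary 3.** Theorems 1(b) and 2 hold, with $\tau=0$, for the spatially semidiscrete method.

Theorem 1(a) covers, for example, $\tau=h$ and $\tau=K_*h^2$. When $\tau<K_*h^2$, I do not prove that the mesh stays regular beyond $T_0$. Theorem 2 shows that loss of mesh regularity, which can be checked during a computation, is the only possible obstruction.

### The idea

We transfer the strategy that Målqvist and Stillfjord [13] used for thermoviscoelastic Joule heating, building on [14, 15]. They compare the finite element solution with the *time-discrete* solution. They bound all other errors by the error in one parabolic unknown, whose equation has a quadratic gradient source. They estimate the time increments of a Ritz-type projection by duality.

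Here the parabolic unknown is the distance to the time-discrete surface, measured by projecting the vertices as in [5]. The unknown that it controls is the tangential motion of the mesh. The leading tangential force is quadratic in the gradient of the distance, like the Joule heating term.

With linear elements, the tangential velocity may have a gradient of order one that oscillates on the mesh scale. Lemma 8 shows that the Ritz projection on such a moving mesh still has second-order increments. Section 7 deals with the remaining difficulty, which is that the inverse inequalities are exactly critical when $\tau\lesssim h^2$.

## 2. The time-discrete flow

Define $Y^0=\mathrm{id}$ and $Y^{m+1}=F(Y^m)$, where $F(Y)=(1-\tau\Delta_Y)^{-1}Y$.

**Proposition 4.** For each integer $s\ge4$ and all sufficiently small $\tau$, the $Y^m$ are smooth embeddings, and $\|Y^m-X(t_m)\|_{H^s}\le C_s\tau$ for $t_m\le T$.

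*Proof.* We use a corrector in the manner of Strang [16]; compare [9, 11]. Notation in this proof is local.

*Consistency.* Let $\mathbf H(Z)=\Delta_ZZ=H\nu$, and let $\mathrm{II}$ be the second fundamental form. For a variation $E=f\nu+E_T$ with $E_T$ tangential, the standard variation formula is
$$D\mathbf H[E]=(\Delta f+|\mathrm{II}|^2f)\nu-H\nabla f+\partial_{E_T}\mathbf H.\tag{3}$$
Let $X_1$ solve
$$\partial_tX_1-D\mathbf H(X)[X_1]=k:=\Delta_X\partial_tX-\tfrac12\partial_t^2X,\qquad X_1(0)=0.$$
Since $\partial_t\nu=-\nabla H$, the normal component satisfies $\partial_tf=\Delta f+|\mathrm{II}|^2f+k\cdot\nu$. Given $f$, the remaining equation is a linear ODE at each point. So a smooth $X_1$ exists on $[0,T]$.

For $Z^m=(X+\tau X_1)(t_m)$, Taylor expansion gives
$$(1-\tau\Delta_{Z^m})Z^{m+1}-Z^m=O(\tau^3)\quad\text{in }H^s.$$
Write $Z=Z^m$, $\Delta=\Delta_Z$ and $R=(1-\tau\Delta)^{-1}$. The operators $R:H^s\to H^s$ and $\tau R:H^{s-2}\to H^s$ are uniformly bounded. Hence $Z^{m+1}-F(Z^m)=O(\tau^3)$.

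The map $Y\mapsto\Delta_Y\in\mathcal L(H^s,H^{s-2})$ is smooth near $Z$ in $H^s$, and
$$F(Y)=\big(1-\tau R(\Delta_Y-\Delta)\big)^{-1}RY.$$
Thus $F$ has uniformly bounded second derivative on a ball of fixed radius about $Z$.

*Linear stability.* Let $E'=DF(Z)E$, $g=Rf$ and $G=E'-E_T-g\nu$. Differentiating $(1-\tau\Delta_Y)(F(Y)-Y)=\tau\mathbf H(Y)$ gives
$$(1-\tau\Delta)(E'-E)=\tau D\mathbf H[E]+\tau^2(D\Delta[E])R\mathbf H.$$
We have $G=E'-E+(f-g)\nu$ and $(1-\tau\Delta)(f-g)=-\tau\Delta f$. So the term $\tau\nu\Delta f$ from (3) cancels in $(1-\tau\Delta)G$. Substituting $f=g-\tau\Delta g$ in the first-order terms yields
$$(1-\tau\Delta)G=\tau(\mathcal D_1g+\mathcal D_0E)+\tau^2(\mathcal D_3g+\mathcal D_2E),$$
where $\mathcal D_j$ is a differential operator of order at most $j$ with uniformly smooth coefficients. Therefore
$$\|G\|_{H^s}\le C\tau(\|g\|_{H^{s+1}}+\|E\|_{H^s}).$$

Put $|f|_s^2=((1-\Delta)^sf,f)$, in the metric of $Z^m$, and $N_m(E)^2=|f|_s^2+|E_T|_s^2$. The spectral theorem gives
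$$|g|_s^2+2\tau|g|_{s+1}^2\le(1+2\tau)|f|_s^2.$$
Young's inequality now gives $N_m(E')\le(1+C\tau)N_m(E)$. Also $N_{m+1}\le(1+C\tau)N_m$.

*Conclusion.* The numbers $\epsilon_m=N_m(Y^m-Z^m)$ satisfy $\epsilon_0=0$ and
$$\epsilon_{m+1}\le(1+C\tau)\epsilon_m+C\epsilon_m^2+C\tau^3.$$
By induction, $\epsilon_m\le C\tau^2$. Each $Y^m$ is smooth by elliptic regularity, and is an embedding because it is $C^1$-close to $X(t_m)$. ∎

Fix $s$ large. The surfaces $\Sigma^m=Y^m(\Gamma(0))$ have tubular neighbourhoods of uniform width. Denote the signed distance, nearest-point projection and normal by $d_m$, $\pi_m$ and $\nu_m=\nabla d_m$. Define
$$V^m=\tau^{-1}(Y^{m+1}-Y^m)\circ(Y^m)^{-1}\circ\pi_m.$$

Call a function *tame* if its $C^4$ norm is bounded independently of $m,\tau,h$. By Proposition 4 and the implicit function theorem, $V^m,d_m,\pi_m,\nu_m$ are tame. So are the difference quotients in time of the last three. Moreover, $(\mathrm{id}+\tau V^m)(\Sigma^m)=\Sigma^{m+1}$, and
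$$V^m=\Delta_{\Sigma^m}(\mathrm{id}+\tau V^m)\quad\text{on }\Sigma^m.\tag{4}$$

## 3. Finite element tools

Fix $\Lambda\ge\Lambda_0$. Constants in $\lesssim$ and $O(\cdot)$ depend only on the flow and on $\Lambda$. Both $h$ and $\tau$ are small. Set
$$\ell=(\tau+h^2)^{1/2},\qquad\sigma=h(h+\tau^{3/4}),\qquad\text{so that}\qquad h\ell^2\le h^2+\tau h\le\sigma\lesssim h\ell.$$

Define $p^m\in S_h^3$ and $e^m\in S_h$ by their nodal values $\pi_m(x_j^m)$ and $d_m(x_j^m)$. Call level $m$ *$\Lambda$-admissible* if these are defined, $p^m(\Gamma_h^0)$ is $\Lambda$-regular, and
$$L^m=\pi_m\circ p^m:\Gamma_h^0\to\Sigma^m$$
is a homeomorphism.

At such a level, we regard functions on $\Gamma_h^0$ as functions on $\Sigma=\Sigma^m$ through $L^m$, and we often drop the index $m$. The symbols $(\cdot,\cdot)$ and $\|\cdot\|$ refer to $L^2(\Sigma)$, while $\|\cdot\|_1$ and $\|\cdot\|_{1,\infty}$ are the $H^1$ and $W^{1,\infty}$ norms. Put
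$$a(f,g)=(\nabla f,\nabla g)+(f,g),\qquad B(f,g)=(f,g)+\tau a(f,g),\qquad\|f\|_\ell=\|f\|+\ell\|f\|_1.$$
Let $[f]$ be the piecewise constant function whose value on each element is the $W^{1,\infty}$ norm of $f$ there.

We use standard inverse and interpolation estimates. In particular, for $\varphi\in S_h$ and tame $f$,
$$B(\varphi,\varphi)\simeq\|\varphi\|_\ell^2,\qquad\|[\varphi]\|_{L^q}\simeq\|\varphi\|_{W^{1,q}},\qquad|(1-I_h)(f\varphi)|+h[(1-I_h)(f\varphi)]\lesssim h^2[\varphi].$$
We also use the two-dimensional inequalities $\|f\|_{L^4}^2\lesssim\|f\|\|f\|_1$ and $\|f\|_{L^\infty}^2\lesssim\|f\|\|f\|_{1,\infty}$.

Let $R_h$ be the $a$-orthogonal projection onto $S_h$. We quote one result: on a smooth closed surface, for linear elements lifted from a quasi-uniform inscribed triangulation,
$$\|R_hf\|_{1,\infty}\le C\|f\|_{1,\infty}.$$
See Demlow [17, Theorem 3.2], and [18, §3.4] for this form. The constant depends on the mesh regularity, the tubular width and finitely many derivatives of the surface, so it is uniform here.

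Define
$$b=d_m\circ p,\qquad r=R_hb,\qquad\eta=b-r,\qquad\theta=e+r,\qquad u=b+e=\eta+\theta.$$
The function $\theta\in S_h$ is our parabolic unknown. Since $b$ vanishes at the vertices, $|b|+h[b]\lesssim h^2$. The quoted bound and Aubin–Nitsche duality give
$$\|\eta\|+\|r\|\lesssim h^2,\qquad\|\eta\|_{1,\infty}+\|r\|_{1,\infty}\lesssim h.\tag{5}$$

Define $A:S_h\to S_h$ by $(A\varphi,\chi)=a(\varphi,\chi)$.

**Lemma 5.** For $\varphi\in S_h$, we have $\|\varphi\|_{1,\infty}^2\lesssim h^{-1}\|\varphi\|_1\|A\varphi\|$.

*Proof.* Let $\zeta=(1-\Delta)^{-1}A\varphi$. Then $\varphi=R_h\zeta$ and $\|\zeta\|_{H^2}\lesssim\|A\varphi\|$. Hence
$$\|\varphi-\zeta\|_1+\|\varphi-I_h\zeta\|_1\lesssim h\|A\varphi\|\lesssim\|\varphi\|_1.$$
Inverse estimates give $\|\varphi\|_{1,\infty}\lesssim\|A\varphi\|+h^{-1/2}\|\zeta\|_{W^{1,4}}$. Now use $\|\zeta\|_{W^{1,4}}^2\lesssim\|\zeta\|_1\|\zeta\|_{H^2}$. ∎

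**Lemma 6.** Let $f\in C^2(\Sigma)$ satisfy $|\nabla f|+\ell|\nabla^2f|\le g$, with $g$ piecewise constant. For $\varphi,\chi\in S_h$,
$$|B(I_h(f\varphi),\chi)-B(\varphi,I_h(f\chi))|\lesssim\ell\big(\|g\varphi\|+\ell\|g\nabla\varphi\|\big)\|\chi\|.$$

*Proof.* Without $I_h$, the difference equals $-\tau(2\nabla f\cdot\nabla\varphi+\varphi\Delta f,\chi)$, which obeys the bound. On each element, $\iota_\varphi=(1-I_h)(f\varphi)$ satisfies
$$\|\iota_\varphi\|+h\|\nabla\iota_\varphi\|\lesssim h^2g(\ell^{-1}\|\varphi\|+\|\nabla\varphi\|)\lesssim hg\|\varphi\|.$$
Use the first bound and an inverse estimate for $B(\iota_\varphi,\chi)$. Use the second for $B(\varphi,\iota_\chi)$. ∎

**Lemma 7.** Suppose that $\varphi\in S_h$ satisfies
$$|B(\varphi,\chi)|\le\alpha\|\chi\|_{L^1}+\beta\|\chi\|_{W^{1,1}}+\beta\|\chi\|_\ell\qquad\text{for all }\chi\in S_h.$$
Then $\ell^{-1}\|\varphi\|_{L^\infty}+\|\varphi\|_{1,\infty}\lesssim\alpha(h\ell)^{-1/2}+\beta(h\ell)^{-1}$.

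*Proof.* By Hahn–Banach, $B(\varphi,\cdot)$ is a sum of three functionals, each bounded by one of the three terms. We may therefore treat the terms separately. For the third, $\|\varphi\|_\ell\lesssim\beta$, and inverse estimates finish the proof.

For the other two, fix $y\in\Sigma$ and put
$$\omega(x)=\exp\big(-\gamma\sqrt{1+|x-y|^2/\ell^2}\big),\qquad\varphi_\omega=I_h(\omega\varphi),\qquad 0<\gamma\le1.$$
The weight varies by a bounded factor on each element, and $\varphi=I_h(\omega^{-1}\varphi_\omega)$. Lemma 6, with $g\simeq\gamma\omega/\ell$, gives
$$|B(\varphi_\omega,\chi)|\le|B(\varphi,\chi_\omega)|+C\gamma\|\varphi_\omega\|_\ell\|\chi\|.\tag{6}$$
Fix $\gamma$ small enough to absorb the last term when $\chi=\varphi_\omega$. Since $\|\omega\|\lesssim\ell$, we have $\|\chi_\omega\|_{L^1}\lesssim\ell\|\chi\|$ and $\|\chi_\omega\|_{W^{1,1}}\lesssim\|\chi\|_\ell$.

For the second term we obtain $\|\varphi_\omega\|_\ell\lesssim\beta$, and we again use inverse estimates.

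For the first term we obtain $\|\varphi_\omega\|_\ell\lesssim\alpha\ell$. Then (6) gives $\tau\|A\varphi_\omega\|\lesssim\alpha\ell$. Also $h^2\|A\varphi_\omega\|\lesssim\|\varphi_\omega\|$, so $\|A\varphi_\omega\|\lesssim\alpha/\ell$. Lemma 5 gives $\|\varphi_\omega\|_{1,\infty}\lesssim\alpha(h\ell)^{-1/2}$. It follows that $\|\varphi_\omega\|_{L^\infty}^2\lesssim\alpha^2(\ell/h)^{1/2}\le\alpha^2\ell/h$.

In both cases the bounds transfer to $\varphi$ on the elements containing $y$, and $y$ is arbitrary. ∎

## 4. The velocity in one step

Define
$$E=\sigma+\|\theta\|_1,\qquad\mu=h+\|\theta\|_{1,\infty},\qquad M=1+\frac{\|\theta\|_\ell}{h\ell}.$$
The induction hypothesis is
$$\text{level }m\text{ is }\Lambda\text{-admissible, and }M(\mu+\ell)\le\varepsilon.\tag{H$_m$}$$
Here $\varepsilon>0$ is small, depending only on the flow and $\Lambda$. The constants in Sections 4–6 do not depend on $\varepsilon$.

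Assume (H$_m$) and $t_{m+1}\le T$. Two further quantities will bound the tangential velocity:
$$D=\frac{\sigma+(\mu+\ell)E}{\ell^2},\qquad W=\Big(\frac h\ell\Big)^{1/2}+\frac{(\mu+\ell)E}{h\ell^2}.$$
The definitions and the inequalities of Section 3 give
$$h\mu\lesssim E\lesssim Mh,\qquad\|\theta\|_{L^\infty}\lesssim(\varepsilon h\ell)^{1/2},\qquad\ell^2D\lesssim\min(E,\varepsilon h).\tag{7}$$

Write
$$x^{m+1}=x^m+\tau(I_hV+z).$$
With $P=I-\nu\otimes\nu$, define $\psi^\perp=I_h(\nu\cdot\psi)$ and $\psi^\top=I_h(P\psi)$ for $\psi\in S_h^3$.

Let $\delta=h+[\theta]$. By (5), $[u]+[e]\lesssim\delta$. On $\Sigma$ we have $p=\mathrm{id}+b\nu$, so
$$x^m=\mathrm{id}+u\nu+\xi,\qquad\xi=I_h(e\nu)-e\nu,\qquad|\xi|+h[\xi]\lesssim h^2\delta.\tag{8}$$
Since $\nu$ is normal, the metric induced by $x^m$ is $I+2u\nabla\nu+O(\delta^2)$. It has no term linear in $\nabla u$. Hence there are tame $Q_0,Q_1$ such that
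$$\int_{\Gamma_h^m}f\cdot\psi=\int_\Sigma(1+uQ_0+O(\delta^2))f\cdot\psi,\qquad\int_{\Gamma_h^m}\nabla f:\nabla\psi=\int_\Sigma(I+uQ_1+O(\delta^2))\nabla f:\nabla\psi.$$

Insert these expansions in (1). Replacing $I_hV$ by $V$ costs $O((h^2+\tau h)\int[\psi])$. The leading terms $(V,\psi)+(\nabla(\mathrm{id}+\tau V),\nabla\psi)$ cancel by (4). Integration by parts gives
$$(\nabla(u\nu),\nabla\psi)=a(u,\nu\cdot\psi)+(u,\mathcal L_0\psi),$$
where $\mathcal L_0$ is a first-order operator with uniformly $C^1$ coefficients. By superapproximation and the definition of $\theta$,
$$a(u,\nu\cdot\psi)=a(\theta,\psi^\perp)+O\Big(\int h\delta[\psi]\Big).$$
Finally, $|u|+\delta^2+\tau\lesssim\ell+\mu^2$. We obtain, with another such operator $\mathcal L$,
$$B(z,\psi)+a(\theta,\psi^\perp)=(u,\mathcal L\psi)+O\Big(\int(\sigma+[\theta]^2)[\psi]\Big)+O\big((\ell+\mu^2)\|z\|_\ell\|\psi\|_\ell\big).\tag{9}$$

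We have $\|[\theta]^2\|\lesssim\mu E$. By (5) and integration by parts,
$$|(\theta,\mathcal L\psi)|\lesssim E\|\psi\|,\qquad|(\eta,\mathcal L\psi)|\lesssim\min\big(h^2\|\psi\|_1,\ h\|\psi\|_{L^1}\big).$$
Taking $\psi=z$ in (9) and absorbing the last term gives
$$\|z\|_\ell\lesssim E/\ell.\tag{10}$$

Now take $\psi=I_h(\chi\nu)$ with $\chi\in S_h$, for which $\psi^\perp=\chi$. Then take $\psi=I_h(P\chi)$ with $\chi\in S_h^3$, for which $\psi^\perp=0$. By Lemma 6 and (10), moving $\nu$ or $P$ onto $z$ costs $O(E\|\chi\|)$. With $\tilde\theta=\theta+\tau z^\perp$, we get
$$(z^\perp,\chi)+a(\tilde\theta,\chi)=\mathcal R^\perp(\chi),\qquad B(z^\top,\chi)=\mathcal R^\top(\chi).\tag{11}$$
Both remainders satisfy both of the following bounds:
$$|\mathcal R(\chi)|\lesssim(\sigma+\mu E)\|\chi\|_1+(1+\mu^2/\ell)E\|\chi\|_\ell\lesssim\ell D\|\chi\|_\ell,\tag{12}$$
$$|\mathcal R(\chi)|\lesssim h\|\chi\|_{L^1}+\sigma\|\chi\|_{W^{1,1}}+(1+\mu/\ell)E\|\chi\|_\ell.\tag{13}$$

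Coercivity with (12), and Lemma 7 with (13), give
$$\|z^\top\|_\ell\lesssim\ell D,\qquad\|z^\top\|_{1,\infty}\lesssim W.\tag{14}$$
From (10),
$$\|\tilde\theta\|_1\lesssim E,\qquad\|\tilde\theta\|_\ell\lesssim\|\theta\|+\ell E\lesssim Mh\ell.\tag{15}$$
The first equation of (11) can be written $B(\tilde\theta,\chi)=(\theta,\chi)+\tau\mathcal R^\perp(\chi)$. Lemma 7 and (7) therefore give
$$\|\tilde\theta\|_{1,\infty}\lesssim\varepsilon^{1/2}+\tau D/h\lesssim\varepsilon^{1/2}.$$
Using (5), we conclude that $\tilde e:=e+\tau z^\perp=\tilde\theta-r$ satisfies
$$\|\tilde e\|_\ell\lesssim E+h\ell\lesssim\ell D,\qquad\|\tilde e\|_{1,\infty}\lesssim\min(\varepsilon^{1/2},\,h+E/h)\lesssim W.\tag{16}$$

## 5. The new mesh and its Ritz projection

### Projecting the new vertices

On $\Sigma$ define the tame functions
$$q=\mathrm{id}+\tau V,\qquad\hat\nu=\nu_{m+1}\circ q,\qquad\nu'=(\nu-\hat\nu)/\tau.$$
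At each vertex,
$$x^{m+1}=q+\tilde e\hat\nu+\tau y,\qquad y=z^\top+\tilde e\nu'.$$
Put $\Upsilon=[z^\top]+[\tilde e]$. Then $\|\Upsilon\|\lesssim D$, and $\tau\|\Upsilon\|_{L^\infty}\lesssim\tau D/h\lesssim\varepsilon$. Together with (16), this places the new vertices in the tubular neighbourhood of $\Sigma^{m+1}$.

Expand $\pi_{m+1}$ and $d_{m+1}$ about $q+\tilde e\hat\nu$. At the vertices this gives
$$p^{m+1}=q+\tau w,\qquad w=F_1y,\qquad e^{m+1}=\tilde e+\tau\hat\nu\cdot y+\tau^2F_2[y,y].$$
Here $F_1,F_2$ are uniformly bounded, uniformly Lipschitz functions of $(p,\tilde e,\tau y)$. These arguments have bounded difference quotients along edges. Since $|\nu|=|\hat\nu|=1$ and $\nu\cdot z^\top=0$ at the vertices,
$$\hat\nu\cdot y=-\tau\big(\nu'\cdot z^\top+\tfrac12\tilde e|\nu'|^2\big).$$

Regard $w$ as an element of $S_h^3$. Taking differences along edges gives
$$[w]\lesssim\Upsilon,\qquad[e^{m+1}-\tilde e]\lesssim\tau^2(\Upsilon+\Upsilon^2).$$
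The same bounds hold for nodal values, with $|z^\top|+|\tilde e|$ in place of $\Upsilon$. Using (14), (16) and $H^1\subset L^4$, we find
$$p^{m+1}=p^m+\tau(I_hV+w),\qquad\|w\|_\ell\lesssim\ell D,\qquad\|w\|_{1,\infty}\lesssim W,\qquad\tau W\lesssim\varepsilon,\tag{17}$$
$$\|e^{m+1}-\tilde e\|\lesssim\tau^2(D+D^2),\qquad\|e^{m+1}-\tilde e\|_1\lesssim\tau D.\tag{18}$$

Put $G=1+[w]$. The functions $b^m=d_m\circ p^m$ and $p^m-L^m=(\mathrm{id}-\pi_m)\circ p^m$ vanish at the vertices. On each triangle of $\Gamma_h^0$ the map $p^m$ is affine, so their second derivatives change by $O(\tau G)$ from level $m$ to level $m+1$. Interpolation estimates therefore give, on $\Sigma^m$,
$$|b^{m+1}-b^m|+h[b^{m+1}-b^m]\lesssim\tau h^2G,\qquad L^{m+1}=\mathrm{id}+\tau U,\qquad[U-V-w]\lesssim hG.\tag{19}$$

Since $\tau\|U\|_{1,\infty}\lesssim\varepsilon$, the map $\mathrm{id}+\tau U:\Sigma^m\to\Sigma^{m+1}$ is injective. By invariance of domain it is a homeomorphism. Thus **level $m+1$ is $2\Lambda$-admissible**, and norms at the two levels are uniformly equivalent.

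### The increment of the Ritz projection

A direct estimate of $(r^{m+1}-r^m)/\tau$ produces the term $h\|w\|_1$, which is too large. Two cancellations replace it by $h\|w\|$.

**Lemma 8.** We have $\|r^{m+1}-r^m\|_1\lesssim\tau h(1+\|w\|_1)$ and
$$\|r^{m+1}-r^m\|\lesssim\tau\Theta,\qquad\Theta:=\sigma+h\|w\|+\tau\|w\|_1^2.$$

*Proof.* Inverse estimates give $h^2\|G\|+\tau h\|G^2\|\lesssim\Theta$. Let $\dot a=(a_{m+1}-a_m)/\tau$. Expanding the metric induced by $\mathrm{id}+\tau U$ yields
$$\dot a(f,g)=c(U;f,g)+O\Big(\int G|f||g|+\tau G^2|\nabla f||\nabla g|\Big),$$
where
$$c(U;f,g)=\int(\operatorname{div}U)\nabla f\cdot\nabla g-(\partial_{\nabla g}U)\cdot\nabla f-(\partial_{\nabla f}U)\cdot\nabla g.$$
In particular, $|\dot a(f,g)|\lesssim\int G(|f||g|+|\nabla f||\nabla g|)$.

Write $\eta^+=\eta^{m+1}$, which satisfies (5), and $\varphi=(\eta^+-\eta^m)/\tau$. Galerkin orthogonality at the two levels gives
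$$a(\eta^+,\chi)=-\tau\dot a(\eta^+,\chi),\qquad a(\varphi,\chi)=-\dot a(\eta^+,\chi)\qquad(\chi\in S_h).\tag{20}$$
Test the second identity with $\chi=r^{m+1}-r^m$ and use (19). This gives the first assertion, and also $\|\varphi\|_1\lesssim h\|G\|$.

Let $\zeta=(1-\Delta)^{-1}\varphi$. By (19) and (20),
$$\begin{aligned}\|\varphi\|^2&=a(\varphi,\zeta-I_h\zeta)+\dot a(\eta^+,\zeta-I_h\zeta)-\dot a(\eta^+,\zeta)\\&=-c(V;\eta^+,\zeta)-c(w;\eta^+,\zeta)+O(\Theta\|\zeta\|_{H^2}).\end{aligned}$$
Here we used $\int G|\eta^+||\zeta|\lesssim h^2\|G\|\|\zeta\|_{L^\infty}$. Since $V$ is tame, integration by parts gives $|c(V;\eta^+,\zeta)|\lesssim h^2\|\zeta\|_{H^2}$.

With $\Psi=\nabla\zeta$, split $c(w;\eta^+,\zeta)=c_1-c_2$, where
$$c_1=\int\big((\operatorname{div}w)\Psi-\partial_\Psi w\big)\cdot\nabla\eta^+,\qquad c_2=\int\sum_{i=1}^3\Psi_i\nabla w_i\cdot\nabla\eta^+.$$

*First cancellation.* In $c_1$, the normal part of $w$ contributes only $O(\int|w||\Psi||\nabla\eta^+|)$. For the tangential part $v=Pw$, the vector field
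$$(\operatorname{div}v)\Psi-\nabla_\Psi v+\nabla_v\Psi-(\operatorname{div}\Psi)v$$
is divergence free. For smooth fields this follows from the identity $\operatorname{div}(\nabla_v\Psi-\nabla_\Psi v)=\partial_v\operatorname{div}\Psi-\partial_\Psi\operatorname{div}v$, and it extends to $H^1$ fields by density. The field is thus orthogonal to $\nabla\eta^+$, which moves the derivative from $v$ to $\Psi$. Hence
$$|c_1|\lesssim h\|w\|\|\Psi\|_1.$$

*Second cancellation.* Let $\Psi_h\in S_h^3$ be the Clément interpolant of $\Psi$, and put $\chi=I_h(w\cdot\Psi_h)$. The product rule and interpolation estimates give
$$\Big\|\sum_i\Psi_i\nabla w_i-\nabla\chi\Big\|_{L^1}\lesssim(\|w\|+h\|w\|_1)\|\Psi\|_1\lesssim\|w\|\|\Psi\|_1.$$
By (20) and $[\chi]\lesssim G[\Psi_h]$,
$$|(\nabla\chi,\nabla\eta^+)|\le\tau|\dot a(\eta^+,\chi)|+|(\eta^+,\chi)|\lesssim(\tau h\|G^2\|+h\|w\|)\|\Psi\|_1.$$
So $|c_2|\lesssim\Theta\|\zeta\|_{H^2}$.

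Elliptic regularity now gives $\|\varphi\|\lesssim\Theta$. The bound on $b^{m+1}-b^m$ in (19) completes the proof. ∎

Write $\theta^{m+1}=\tilde\theta+\tau\rho$, so that $\tau\rho=(e^{m+1}-\tilde e)+(r^{m+1}-r^m)$. By (17), (18) and Lemma 8,
$$\|\rho\|\lesssim\sigma+\ell^2D+\tau D^2,\qquad\tau\|\rho\|_1\lesssim\tau h+\tau D.$$
Since $\sigma\lesssim\ell^2$ and $E\lesssim1$, these bounds imply
$$\|\rho\|\lesssim E+\mu^2E^2/\ell^2,\qquad\tau\|\rho\|_1\lesssim\sigma+(\mu+\ell)E.\tag{21}$$

## 6. The energy estimate

From now on, norms of $\theta^m$ are taken at level $m$. Since $e^0=0$, (5) gives
$$\|\theta^0\|\lesssim h^2,\qquad E_0+\mu_0\lesssim h,\qquad M_0\lesssim1.$$
In particular, (H$_0$) holds for small $h$ and $\tau$.

**Proposition 9.** If (H$_m$) holds for all $m<n$, where $t_n\le T$, then
$$\max_{m\le n}\|\theta^m\|^2+\tau\sum_{m=1}^nE_m^2\lesssim\sigma^2.\tag{22}$$

*Proof.* Put $\mathcal I=E(\sigma+\|\theta\|)+M(\mu+\ell)E^2$. Test the first equation of (11) with $\tilde\theta$. By (12), (15) and $h\mu\lesssim E$,
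$$\|\tilde\theta\|^2-\|\theta\|^2+2\tau\|\tilde\theta\|_1^2\lesssim\tau\big((\sigma+\mu E)E+E(\|\theta\|+\ell E)+\mu^2EMh\big)\lesssim\tau\mathcal I.$$
The area element changes by a factor $1+O(\tau G)$ between the two levels. Therefore
$$\|\theta^{m+1}\|^2-\|\tilde\theta\|^2\lesssim\tau\Big(\int G\tilde\theta^2+\|\rho\|\|\tilde\theta\|+\tau\|\rho\|^2\Big).$$
By (15), (17), (21) and $\mu E\lesssim\ell$, each term in the bracket is $O(\mathcal I)$:
$$\begin{aligned}\int G\tilde\theta^2&\lesssim(1+D)\|\tilde\theta\|\|\tilde\theta\|_1\lesssim E\|\tilde\theta\|+M(\mu+\ell)E^2,\\ \|\rho\|\|\tilde\theta\|&\lesssim E\|\tilde\theta\|+M\mu^2E^2,\\ \tau\|\rho\|^2&\lesssim(\ell^2+\mu^2)E^2.\end{aligned}$$
The second bound in (21) gives $E_{m+1}^2\lesssim\|\tilde\theta\|_1^2+\mathcal I$. Thus, for some $c>0$,
$$\|\theta^{m+1}\|^2+c\tau E_{m+1}^2\le\|\theta^m\|^2+C\tau\mathcal I_m.$$

For $m=0$ we have $\tau\mathcal I_0\lesssim\tau h\sigma+\tau\ell h^2\lesssim\sigma^2$. For $m\ge1$ and small $\varepsilon$,
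$$C\mathcal I_m\le\tfrac c2E_m^2+C'(\sigma^2+\|\theta^m\|^2).$$
Summation and Gronwall's lemma prove (22). ∎

By (22) and an inverse estimate, $(\tau+h^2)E_m^2\lesssim\sigma^2$. So for $1\le m\le n$,
$$E_m\lesssim\frac\sigma\ell\lesssim h,\qquad M_m\lesssim1,\qquad\mu_m\lesssim\kappa:=\frac{\sigma}{h\ell}\le\frac h\ell+\tau^{1/4}.\tag{23}$$

## 7. Closing the induction

**Proposition 10.** Given $\Lambda$, a sufficiently small $\varepsilon$, and $\vartheta>0$, there are $K_*,T_0,h_0,\tau_0>0$ with the following property. Let $h\le h_0$, $\tau\le\tau_0$ and $0<t_n\le T$, and assume (H$_m$) for all $m<n$. Then:

- (i) $M_n(\mu_n+\ell)\le\varepsilon$;
- (ii) $\tau\sum_{m<n}W_m\le\vartheta$, provided that $\tau\ge K_*h^2$ or $t_n\le T_0$.

*Proof.* **The case $\tau\ge K_*h^2$.** By (23), $M_n(\mu_n+\ell)\lesssim\kappa+\ell$. Use (22) and $\mu\lesssim E/h$ for $m\ge1$, and the initial bounds for $m=0$. This gives
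$$\tau\sum_{m<n}W_m\lesssim(h/\ell)^{1/2}+\kappa+\kappa^2+\ell.$$
Since $h/\ell\le K_*^{-1/2}$, both assertions hold for large $K_*$ and small $h_0,\tau_0$. Fix such a $K_*$.

**The case $\tau<K_*h^2$.** Constants may now depend on $K_*$. We have $\ell\simeq h$, $\sigma\simeq h^2$ and $h^2\le E_m\lesssim h$. Estimate (23) gives only $\mu_n\lesssim1$, so we need parabolic smoothing.

Put $J=|\log h|^{1/2}$ and $\lambda_m=E_m^2/h^4\ge1$. Then
$$\tau\sum_{m=0}^n\lambda_m\lesssim1,\qquad W_m\lesssim1+\frac{\mu_m}{h}\lambda_m^{1/2}\lesssim\lambda_m.\tag{24}$$

*Step 1: the initial layer.* By (9) and (10),
$$|B(z,\psi)|\lesssim\mu(\|\psi\|_{W^{1,1}}+\|\psi\|_\ell).$$
Lemma 7 gives $\|z\|_{L^\infty}\lesssim\mu/h$. By (5), $\mu\lesssim h+\|e\|_{L^\infty}/h$. At each vertex,
$$|e^{m+1}|\le|x^{m+1}-q|\le|e^m|+\tau|z|.$$
Hence $h^2+\|e^m\|_{L^\infty}\le h^2\exp(Ct_m/h^2)$. For small $h$ it follows that
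$$\mu_m\le h^{1/2}\qquad\text{if }m\le n\text{ and }t_m\le Jh^2.\tag{25}$$

*Step 2: an $H^1$ estimate.* Equations (11) and (12) say that $z^\perp+A\tilde\theta=f$ for some $f\in S_h$ with
$$\|f\|^2\lesssim(h+\mu E/h)^2\lesssim h^2+\lambda E^2.$$
Testing with $A\tilde\theta$ gives
$$\|\tilde\theta\|_1^2+\tau\|A\tilde\theta\|^2\le\|\theta\|_1^2+\tau\|f\|^2.$$
Since $\tau\|Az^\perp\|\lesssim\|z^\perp\|$, we also have $\|A\theta\|\lesssim\|A\tilde\theta\|+\|f\|$.

Passing from $\|\tilde\theta\|_1^2$ to $\|\theta^{m+1}\|_1^2$ adds at most
$$C\tau\big((1+W)E^2+E\|\rho\|_1+\tau\|\rho\|_1^2\big).$$
By (21) and $\mu\lesssim\min(1,E/h)$, we have both $\|\rho\|\lesssim E+h\lambda E$ and $\|\rho\|^2\lesssim\lambda E^2$. Moreover, $E^2/h\le h^2+\lambda E^2$. By (24) and inverse estimates, the added amount is therefore $O(\tau(h^2+\lambda E^2))$.

Thus $H_m=(\sigma^2+\|\theta^m\|_1^2)/h^2\simeq h^2\lambda_m$ satisfies
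$$H_{m+1}+c\tau h^{-2}\|A\theta^m\|^2\le(1+C\tau\lambda_m)H_m+C\tau.$$
By (24) and Gronwall's lemma, for every $k\le n$,
$$H_n+\tau h^{-2}\sum_{m=k}^{n-1}\|A\theta^m\|^2\lesssim H_k+t_n-t_k.\tag{26}$$

*Step 3: proof of (i).* By (24), $\tau\sum_mH_m\lesssim h^2$. So for small $h$, every subinterval of $[0,t_n]$ of length $Jh^2$ contains a time $t_k$ with $H_k\lesssim1/J$.

If $t_n>Jh^2$, choose such a time in $[t_n-Jh^2,t_n]$. Then (26) gives
$$\mu_n^2\lesssim H_n\lesssim J^{-1}+Jh^2.$$
Otherwise use (25). In both cases $\mu_n\to0$ uniformly as $h\to0$. Since $M_n\lesssim1$, assertion (i) follows.

*Step 4: proof of (ii).* If $t_n>Jh^2$, choose $t_k\le Jh^2$ with $H_k\lesssim1/J$. Otherwise put $k=n$. Use (25) for $m<k$, and Lemma 5, (24) and (26) for $m\ge k$:
$$\begin{aligned}\tau\sum_{m<n}\frac{\mu_m^2}{h^2}&\lesssim Jh+t_n+h^{-3}\Big(\tau\sum_{m=k}^{n-1}\|\theta^m\|_1^2\Big)^{1/2}\Big(\tau\sum_{m=k}^{n-1}\|A\theta^m\|^2\Big)^{1/2}\\&\lesssim(J^{-1}+t_n)^{1/2}.\end{aligned}$$
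By (24) and Cauchy–Schwarz,
$$\tau\sum_{m<n}W_m\lesssim(J^{-1}+t_n)^{1/4}.$$
This proves (ii) for small $T_0\le T$ and small $h_0$. ∎

## 8. Proofs of the main results

**The error estimates.** Suppose that (H$_m$) holds for all $m<n$. By (5), (8), (22) and (23), on $\Sigma^n$,
$$\|x^n-\mathrm{id}\|\lesssim\sigma\lesssim\tau+h^2,\qquad\|x^n-\mathrm{id}\|_1\lesssim h,\qquad\|x^n-\mathrm{id}\|_{L^\infty}\lesssim h+(\sigma\kappa)^{1/2}\lesssim h+\tau.$$
Proposition 10(i) gives $\|x^n-\mathrm{id}\|_{1,\infty}\lesssim\varepsilon$, so $x^n$ is a uniformly bi-Lipschitz embedding of $\Sigma^n$. By Proposition 4, the map
$$\Phi=x^n\circ(L^n)^{-1}\circ Y^n\circ X(t_n)^{-1}$$
satisfies the bounds in (2).

For the vertex trajectories, compare (17) with $Y^{m+1}=Y^m+\tau V^m(Y^m)$. Gronwall's lemma and (23) give
$$\|p^n-I_hY^n\|\lesssim\tau\sum_{m<n}\ell D_m\lesssim h.$$
Since $\|x^n-p^n\|\lesssim\sigma$, Proposition 4 gives the remaining bound in (2).

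It therefore suffices to propagate (H$_m$).

**Proof of Theorem 1.** Let $C_V$ bound the ambient derivatives $DV^m$. This constant does not depend on the mesh. Choose
$$\Lambda=\Lambda_0\exp(2C_VT+1).$$
Assume (H$_m$) for $m<n$. By (17), the affine map from a triangle of $p^m(\Gamma_h^0)$ to its successor has singular values in $[1-s_m,1+s_m]$, where
$$s_m=\tau\big(C_V+C_\Lambda(h+W_m)\big)\le\tfrac12.$$
So $p^n(\Gamma_h^0)$ is regular with constant
$$\Lambda_0\exp\Big(2C_VT+2C_\Lambda\Big(Th+\tau\sum_{m<n}W_m\Big)\Big).$$

Apply Proposition 10 with $\vartheta=1/(4C_\Lambda)$, and take $Th_0\le\vartheta$. In both cases (a) and (b), the constant above is at most $\Lambda$. Together with Proposition 10(i), this proves (H$_n$). Finally, $\|x^n-p^n\|_{1,\infty}\lesssim\varepsilon$ shows that $\Gamma_h^n$ is $2\Lambda$-regular, so the next step is well defined. ∎

**Proof of Theorem 2.** Take $\Lambda=2\max(\Lambda',\Lambda_0)$. Suppose that the induction hypothesis holds at all levels below some $m<n$. Then level $m$ is $2\Lambda$-admissible, and Proposition 10(i) gives $M_m(\mu_m+\ell)\le\varepsilon$.

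The surface $\Gamma_h^m$ is $\Lambda'$-regular by assumption, and $\|x^m-p^m\|_{1,\infty}\lesssim\varepsilon$. For small $\varepsilon$, the projected mesh is therefore $\Lambda$-regular. This proves (H$_m$) for every $m<n$. ∎

**Proof of Corollary 3.** Fix $h$. The semidiscrete method is an ODE for the vertices, smooth on the set of nondegenerate meshes, and (1) is a consistent one-step method for it.

In Theorem 1(b), the iterates stay in a compact subset of that set. So the ODE solution exists on $[0,T_0]$ and is their limit as $\tau\to0$. In the setting of Theorem 2, if the ODE solution is $\Lambda'$-regular on $[0,t]$, then the iterates converge to it and are $2\Lambda'$-regular for small $\tau$. In both cases (2) passes to the limit by Arzelà–Ascoli and weak lower semicontinuity. ∎
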